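\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bk}{\mathbf k}
\newcommand{\bB}{\mathbf B}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\title[Elliptic systems with quadratic growth]{A necessary and sufficient condition\\ for inverse regularity of planar elliptic systems\\ with quadratic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

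\begin{abstract}
Inverse regularity is characterised for $H^1$-solutions of planar elliptic systems that are quadratic in the gradient. The systems may be quasi-linear and of higher order. Averaging over the unit circle attaches an ordinary differential equation to each system, and all solutions are as regular as their data if this equation has a convex, homogeneous Lyapunov function. The condition is also necessary, both for constant coefficients and for strongly elliptic systems of second order. Sufficiency is derived from an exact paralinearisation and an interaction estimate, necessity from branching families of point charges. For the von~Karman equations, $H^1$-solutions with a bounded stress function are smooth, whereas an unbounded solution exists for zero data.
\end{abstract}
\maketitle

\section{Introduction}

This article gives a structure condition that is both necessary and sufficient for inverse regularity of elliptic systems with quadratic growth in the plane. A typical member of the class is
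\begin{equation}\label{model}
 \dv(A(u)\nabla u)=B(u)(\nabla u,\nabla u)+f\quad\text{in }\Omega\subset\R^2,
\end{equation}
and the question is whether a solution given in $H^1$ must be as regular as $f$ permits.

The point of departure is the theory of J.~Johnsen \cite{J}. It answers such questions by a parametrix formula when the non-linear terms are of product type and \emph{moderate}, ie of lower order than the linear part on a space containing $u$. Quasi-linear problems are left open in \cite[Sect.~8.2]{J}. In the plane, $H^1$ is the corner of Johnsen's quadratic standard domain, for products of two gradients as well as for his main example, the von~Karman equations. At this corner the products are just defined, as elements of $L_1$, and they have the full order.

The answer then depends on the algebraic structure, for J.~Frehse \cite{Fr} found a system with a bounded discontinuous solution. Sufficient conditions of quite different appearance are known: the Jacobian structure of H.~Wente \cite{We}, the smallness and one-sided conditions of S.~Hildebrandt, K.-O.~Widman and M.~Wiegner \cite{HW,Wi}, the harmonic maps of F.~H\'elein \cite{He}, and the antisymmetric potentials of T.~Rivi\`ere \cite{Ri}; cf also \cite{DF}. Further counterexamples were given by L.~Beck and J.~Frehse \cite{BF}.

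It is shown here that the matter is decided by an ordinary differential equation, which is computed from the coefficients by two integrations over the unit circle. Inverse regularity holds precisely when this equation has a convex Lyapunov function.

Section~\ref{prelim} collects the tools. Sufficiency is proved in Section~\ref{suff} and necessity in Section~\ref{nec}. Singular solutions with zero data are constructed in Section~\ref{sing}. The von~Karman equations and other examples follow in Section~\ref{appl}, and the limits of the results are described in Section~\ref{final}.

\subsection{The class of problems}
Let $V$ be a finite-dimensional Euclidean space. For $u\colon\Omega\to\R^N$ set
\[
 \cN(u)=\dv(A(u)\nabla u)-Q(u),\qquad Q(u)=B(u)(\nabla u,\nabla u),
\]
where $A(y)\colon\R^N\otimes\R^2\to V\otimes\R^2$ is linear, and $B(y)$ is a symmetric $V$-valued bilinear form on $\R^N\otimes\R^2$. The systems to be studied are
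\begin{equation}\label{sys}
 P\,\cN(u)=P(f+\dv h)\quad\text{in }\mathcal D'(\Omega),
\end{equation}
with $u$, $f$, $h$ locally in $H^1$, $L_1$, $L_2$, respectively. Here $P=P(\partial)$ is a homogeneous operator of order $d\ge0$ with real constant coefficients, $P(\xi)\colon V\to\R^N$. By passing to a quotient of $V$, it is arranged that $P(\xi)m\equiv0$ only for $m=0$. The choice $P=I$ gives \eqref{model}, while $d=2$ for the von~Karman and Navier--Stokes equations.

With $a(y,\xi)v=(A(y)(v\otimes\xi))\xi$, the system is assumed \emph{elliptic}: $P(\xi)a(y,\xi)$ is invertible for $\xi\ne0$. Two cases are considered.
\begin{itemize}
\item[(C)] \emph{Composition type.} $A$ and $B$ are $C^\infty$ on an open set $\cO\subset\R^N$, and each solution takes its values in some compact set $K\subset\cO$.
\item[(P)] \emph{Product type.} $A$ and $B$ are constant and solutions may be unbounded. Then $K=\cO=\R^N$.
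\end{itemize}

Solutions and data are measured on discs $D=D(x,r)$ by the scale invariant quantities
\[
 [u]_D=\sup_{D'\subset D}\frac1{|D'|}\int_{D'}|u-u_{D'}|,\qquad
 \|f,h\|_D=\|f\|_{L_1(D)}+\|h\|_{L_2(D)},
\]
where $u_{D'}$ is the mean over the disc $D'$. A \emph{modulus} is a positive non-decreasing function $\omega$ such that $r^{-\alpha}\omega(r)$ is non-increasing for some $\alpha<1$. The inverse regularity property is the following.
\begin{itemize}
\item[(IR)] If $\omega$ is a modulus and $u$ solves \eqref{sys} with $\|f,h\|_{D(x,r)}\le\omega(r)$ for all discs in $\Omega$, then $[u]_{D(x,r)}=O(\omega(r))$ for $r\to0$, locally uniformly in $x$.
\end{itemize}
For $\omega(r)=r^\alpha$, $0<\alpha<1$, the conclusion is $u\in C^\alpha$, by Campanato's theorem.

\subsection{The asymptotic system}
The symbol $\Gamma(y,\xi)=(P(\xi)a(y,\xi))^{-1}P(\xi)$ is even and homogeneous of degree $-2$ in $\xi$. For $m\in V$ let
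\begin{align*}
 L(y)m&=\frac1{4\pi^2}\int_{|\xi|=1}\Gamma(y,\xi)m,\\
 q(y,m)&=\frac1{4\pi^2}\int_{|\xi|=1}B(y)\bigl(\Gamma(y,\xi)m\otimes\xi,\ \Gamma(y,\xi)m\otimes\xi\bigr).
\end{align*}
The \emph{asymptotic system} of \eqref{sys} is
\begin{equation}\label{ode}
 \dot y=L(y)m,\qquad \dot m=q(y,m).
\end{equation}
Formally it describes a weak point singularity: $y(t)$ is the value of $u$ at distance $e^t$ from the point, and the \emph{charge} $m(t)$ is the integral of $Q(u)$ within this distance.

\begin{defn}
A \emph{gauge} over an open set $U\subset\R^N$ is a function $H$ on $U\times V$ such that, for some $c>0$,
\begin{itemize}
\item[(G1)] $H(y,\cdot)$ is convex and positively homogeneous of degree $1$, and $c^{-1}|m|\le H(y,m)\le c|m|$;
\item[(G2)] $|H(y,m)-H(y',m)|\le c|y-y'||m|$;
\item[(G3)] $H$ is non-increasing along every solution of \eqref{ode} in $U\times V$.
\end{itemize}
\end{defn}

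\begin{thm}[The Gauge Criterion]\label{main}
Let \eqref{sys} be of type \textup{(P)}, or of type \textup{(C)} with $L(y)$ surjective for all $y\in\cO$. Then the following are equivalent.
\begin{itemize}
\item[(i)] There is a gauge independent of $y$ in case \textup{(P)}, respectively a gauge over every open $U\Subset\cO$ in case \textup{(C)}.
\item[(ii)] For every $K$ and $\beta\in\,]0,1[\,$ there are $\eps,\lambda\in\,]0,1[\,$ and $c$ such that every $K$-valued solution in $D(x,r)$ with $\|\nabla u\|_{L_2(D(x,r))}\le\eps$ fulfils
\begin{equation}\label{decay}
 [u]_{D(x,\lambda r)}\le\lambda^\beta[u]_{D(x,r)}+c\|f,h\|_{D(x,r)}.
\end{equation}
\item[(iii)] The system has the property \textup{(IR)}.
\end{itemize}
Surjectivity is only needed for \textup{(iii)}$\Rightarrow$\textup{(i)}. Under \textup{(i)}, all solutions with $C^\infty$ data are $C^\infty$.
\end{thm}

For \eqref{model} with the Legendre--Hadamard condition one has $m\cdot L(y)m>0$ for $m\ne0$, so $L(y)$ is automatically surjective. In case (P), condition (i) just says that $\dot m=q(m)$ has a \emph{compact, convex, forward invariant neighbourhood of the origin}; $H$ is its Minkowski functional.

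Variational structure, Wiegner's one-sided condition and the Navier--Stokes non-linearity all produce gauges by short calculations, cf Section~\ref{appl}. (The theorems in \cite{Ri,Wi} also allow measurable coefficients, which are not treated here.) For the von~Karman equations the outcome is twofold.

\begin{thm}\label{vK}
Let $u_1,u_2\in H^1(\Omega)$ solve
\begin{equation}\label{vKeq}
 \Delta^2u_1-[u_1,u_2]=f_1,\qquad \Delta^2u_2+[u_1,u_1]=f_2
\end{equation}
with smooth $f_1$, $f_2$, the bracket being taken in divergence form. If $u_2$ is locally bounded, then $u_1,u_2\in C^\infty(\Omega)$. However, for $f_1=f_2=0$ there is an $H^1$-solution in a disc with $u_2=-4\log\log\frac1{|x|}+O(1)$ for $x\to0$.
\end{thm}

\subsection{On the method}
An $H^1$-solution may have many weak singularities, which merge when viewed at coarser scales. Between mergers the charges follow \eqref{ode}, and at a merger they are added. A gauge decreases under both operations, and this is why convexity enters. The errors are controlled because any two bits of mass interact at essentially one scale, namely their distance.

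Several ideas are borrowed. The system \eqref{ode} is analogous to the asymptotic system behind the weak null condition for wave equations \cite{LR}, and the quadratic bound on interactions plays the role of J.~Glimm's \cite{Gl}. The closest analytic precursor is D.~Stolyarov's proof of Maz$'$ya's $\Phi$-inequalities \cite{St}, whose cancellation condition corresponds to $q=0$; the use of medians and the summation over scales in Lemma~\ref{inter} are as in the quadratic case there. The paralinearisation goes back to J.-M.~Bony \cite{Bo}, with all remainders retained as in \cite{J}. The final decay argument is of the kind used in \cite{CWY}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
Throughout $D_r=D(0,r)$, and $\|\cdot\|_p$ and $\|\cdot\|_*$ refer to $L_p(\R^2)$ and $\mathrm{BMO}(\R^2)$. Let $\Psi\in C_0^\infty(\R^2)$ be real and radial, equal to $1$ for $|\xi|\le\frac{11}{10}$ and to $0$ for $|\xi|\ge\frac{13}{10}$, and set
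\[
 \Phi=\Psi-\Psi(2\cdot),\qquad \tilde\Phi=\Psi+\Psi(2\cdot)-2\Psi(8\cdot),\qquad \phi=-\xi\cdot\nabla\Psi .
\]
For $j\in\Z$, the multipliers $\Psi(2^{-j}\xi)$, $\Phi(2^{-j}\xi)$ and $\tilde\Phi(2^{-j}\xi)$ applied to a given function $v$ yield $v^j$, $v_j=v^j-v^{j-1}$ and $\tilde v_j=v^j+v^{j-1}-2v^{j-3}$. The weights $W_j(x)=(1+2^j|x|)^{-4}$ satisfy
\[
 4^jW_j*W_j\lesssim W_j,\qquad W_j(x+z)\le(1+2^j|z|)^4W_j(x).
\]

The following consequences of the John--Nirenberg inequality are standard; they hold for $1\le p<\infty$, also at non-dyadic scales:
\begin{equation}\label{bmo}
 \|v_j\|_\infty+2^{-j}\|\nabla v^j\|_\infty+
 \Bigl(\int4^jW_j(x-x')|v(x')-v^j(x)|^p\,dx'\Bigr)^{1/p}\lesssim\|v\|_* .
\end{equation}
The paraproduct estimate of R.~Coifman and Y.~Meyer \cite{CM} is used in the form
\begin{equation}\label{cm}
 \Bigl\|bw-\sum_{j\in\Z}b^{j-3}w_j\Bigr\|_2\lesssim\|b\|_*\|w\|_2,\qquad b\in L_\infty,\ w\in L_2 .
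\end{equation}

\subsection{Point charges}
For a real radial $\varphi\in C_0^\infty(\R^2\setminus0)$ let $\langle\varphi\rangle=\int_0^\infty\varphi(r)\,dr/r$ and $k_\varphi(y,\cdot)=-\mathcal F^{-1}(\varphi\,\Gamma(y,\cdot))$. This is a real, even Schwartz function. Polar coordinates and Parseval's formula give
\begin{equation}\label{kern}
\begin{gathered}
 k_\varphi(y,0)=-\langle\varphi\rangle L(y),\qquad
 \int B(y)(\nabla k_\varphi m,\nabla k_\psi m)\,dx=\langle\varphi\psi\rangle\,q(y,m),\\
 P\dv(A(y)\nabla k_\varphi m)=P(\check\varphi\, m).
\end{gathered}
\end{equation}
Here $\langle\phi\rangle=1$, and since $\Phi\tilde\Phi=\Psi^2-\Psi(2\cdot)^2$,
\[
 \langle\Phi\rangle=\langle\Phi\tilde\Phi\rangle=\log2=:\tau .
\]

A fundamental solution, ie a function with $P\dv(A(y)\nabla E\,m)=P(\delta_0m)$, is given by
\[
 E(y,x)=\int_0^\infty\bigl(k_\phi(y,rx)-k_\phi(y,0)1_{r<1}\bigr)\frac{dr}r,\qquad
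 \nabla E(y,x)=\int_0^\infty(\nabla k_\phi)(y,rx)\,dr .
\]
It is smooth for $x\ne0$, and $E(y,rx)=E(y,x)+L(y)\log r$. So $\nabla E\,m$ is homogeneous of degree $-1$, and it is non-trivial for $m\neq0$. By \eqref{kern} and polar coordinates,
\begin{equation}\label{Eq}
 q(y,m)=\int B(y)(\nabla k_\phi m,\nabla E\,m)\,dx=\int_{|x|=1}B(y)(\nabla E\,m,\nabla E\,m).
\end{equation}

\subsection{An interaction lemma}
Let $\nu_j\ge0$ be integrable, and let $\cG_j$ be a grid of squares with side $2^{-j}$. For $S\in\cG_j$ choose $z_S\in\overline S$ minimising $\int_S|x-z|\nu_j\,dx$, and set
\[
 \nu_S=\int_S\nu_j,\qquad \sigma_S=\int_S2^j|x-z_S|\nu_j\,dx,\qquad
 \iota_S=\int_{\R^2\setminus S}W_j(x-z_S)\nu_j\,dx .
\]
A randomly translated grid separates $x$ from $x'$ with probability at most $2^{j+1}|x-x'|$. Hence some grid fulfils, with an absolute constant,
\begin{equation}\label{adapt}
 \sum_{S\in\cG_j}\nu_S\iota_S\lesssim\iint2^j|x-x'|W_j(x-x')\nu_j(x)\nu_j(x')\,dx\,dx'.
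\end{equation}
Such a grid is said to be \emph{adapted} to $\nu_j$. The grids need not be nested.

\begin{lem}\label{inter}
Suppose that $\nu_j\le\nu$ and that $\cG_j$ is adapted to $\nu_j$, for $j$ in a finite set. For $l\in\Z$ let
\[
 s_l(x)=\sum_{j\ge l}\sum_{S\in\cG_j}2^{l-j}\sigma_SW_l(x-z_S).
\]
Then
\[
 \sum_j\sum_{S\in\cG_j}\nu_S\iota_S+\sum_{l\in\Z}4^l\|s_l\|_2^2\lesssim\|\nu\|_1^2 .
\]
\end{lem}

\begin{proof}
The first sum is bounded by means of \eqref{adapt}, since $\sum_j2^j|z|W_j(z)\lesssim1$.

As $\sigma_S\lesssim\nu_S$, one has $s_l\lesssim W_l*\nu$. Moreover $\sum_{l\le j}2^{l-j}W_l(z)\lesssim(1+2^j|z|)^{-1}$, so
\[
 \sum_l4^l\|s_l\|_2^2\lesssim\sum_l4^l\int s_l\,(W_l*\nu)
 \lesssim\sum_j\sum_{S\in\cG_j}\int\frac{\sigma_S\,\nu(x')\,dx'}{1+2^j|z_S-x'|}.
\]
Comparison of $z_S$ with the point of $\overline S$ nearest to $x'$ gives $\sigma_S\lesssim\int_S\min(1,2^j|x-x'|)\nu(x)\,dx$. The right hand side is therefore at most a constant times
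\[
 \iint\sum_j\frac{\min(1,2^j|x-x'|)}{1+2^j|x-x'|}\,\nu(x)\nu(x')\,dx\,dx'\lesssim\|\nu\|_1^2 .\qedhere
\]
\end{proof}

\section{Sufficiency of the gauge condition}\label{suff}

\subsection{The framework}
In this section $U\subset\R^N$ is open, $A$ and $B$ are bounded and Lipschitz on $U$, and $(P(\xi)a(y,\xi))^{-1}$ is bounded for $y\in U$, $|\xi|=1$. There is a gauge $H$ over $U$, normalised so that $|m|\le H\le c_H|m|$. The set $K\subset U$, which may be unbounded, has positive distance to $\R^N\setminus U$. Constants depend only on these objects.

\begin{thm}[The Decay Theorem]\label{dec}
Under these assumptions, statement \textup{(ii)} of Theorem~\ref{main} holds for $K$.
\end{thm}

By Poincar\'e's inequality, $[u]_D\lesssim\|\nabla u\|_{L_2(D)}$, so \eqref{decay} is trivial if $\|f,h\|_D>\eps$. In view of the dilation invariance, consider therefore a $K$-valued solution in $D_8$ with
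\[
 \|\nabla u\|_{L_2(D_8)}\le\eps,\qquad\|f,h\|_{D_8}\le\eps,
\]
where $\eps$ is small. Extend $f$ and $h$ by zero and set
\[
 M=[u]_{D_8},\qquad\eta=M+\|h\|_2\lesssim\eps .
\]
One may assume $M>0$.

Let $\bar u$ be the mean over $D_4$, and replace $u$ by $\bar u+\chi(u-\bar u)$, where $\chi\in C_0^\infty(D_4)$ equals $1$ on $D_3$. Then \eqref{sys} holds in $D_3$, and by the inequalities of John--Nirenberg and Poincar\'e,
\[
 \|u\|_*+\|u-\bar u\|_2+\|u-\bar u\|_4\lesssim M,\qquad\|\nabla u\|_2\lesssim\eps .
\]
By \eqref{bmo}, the points $\bar u$ and $u^j(x)$, for $x\in D_2$ and $j\ge0$, lie within $O(\eps)$ of $K$, hence in $U$. Finally $A$ and $B$ are extended to bounded Lipschitz functions on $\R^N$.

The main step is the next estimate. The trivial bound would have $\eps^2$ in place of $\eps\eta$.

\begin{prop}[The Compensation Estimate]\label{comp}
For $\theta\in C_0^\infty(D_1)$,
\[
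 \Bigl|\int(Q(u)+f)\,\theta\,dx\Bigr|\lesssim(\|f\|_1+\eps\eta)\,\|\nabla\theta\|_4 .
\]
\end{prop}

\subsection{Exact paralinearisation}
Let $j_0=10$ and $F_j=B(u^j)(\nabla u_j,\nabla\tilde u_j)$. Clearly $\sum\|F_j\|_1\lesssim\eps^2$.

\begin{lem}\label{para}
There are $f'$, $h'$, $h''$ with $\|f'\|_1+\|h'\|_2+\|h''\|_2\lesssim\eps M$ such that
\[
 Q(u)=\sum_{j>j_0}F_j+f'+\dv h',\qquad
 A(u)\nabla u=\sum_{l\in\Z}A(u)^{l-3}\nabla u_l+h''.
\]
\end{lem}

\begin{proof}
The second formula follows from \eqref{cm}. With $b=B(u)$, the functions $b^{j-3}(\nabla u^j,\nabla u^j)$ tend to $Q(u)$ in $L_1$. The one with $j=j_0$ has norm $\lesssim\|u-\bar u\|_2^2\lesssim\eps M$, and it is put into $f'$. The successive differences are
\[
 F_j+(b^{j-3}-B(u^j))(\nabla u_j,\nabla\tilde u_j)+2b^{j-3}(\nabla u_j,\nabla u^{j-3})+b_{j-3}(\nabla u^{j-1},\nabla u^{j-1}).
\]

By \eqref{bmo}, $|b^{j-3}-B(u^j)|\lesssim M$, so the second terms contribute $O(M\eps^2)$ to $\|f'\|_1$. The third terms have spectra in dyadic coronas and $L_2$-norms $\lesssim2^jM\|\nabla u_j\|_2$. Application of $\nabla\Delta^{-1}$ to their sum gives $h'$.

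For the fourth terms, interpolation between $L_2$ and $L_\infty$ yields
\[
 \sum_j4^j\|b_j\|_3^3\lesssim M\eps^2,\qquad
 \sum_j2^{-j}\|\nabla u^j\|_3^3\lesssim\sum_j2^{-j}\|\nabla u_j\|_3^3\lesssim M\eps^2 .
\]
By H\"older's inequality they also contribute $O(M\eps^2)$ to $\|f'\|_1$.
\end{proof}

The sources on scales finer than $2^{-j}$ are collected in
\[
 G_j=f+f'+\sum_{l>j}F_l,\qquad j\ge j_0.
\]
It is convenient to write
\[
 \bu_j=(u_j,\,2^{-j}\nabla u_j,\,2^{-j}\nabla\tilde u_j),\qquad
 \bk=(k_\Phi,\,\nabla k_\Phi,\,\nabla k_{\tilde\Phi}),
\]
and $\bB(y)(v,p,\tilde p)=B(y)(p,\tilde p)$, so that $F_j=4^j\bB(u^j)(\bu_j)$. The map $y\mapsto\bk(y,\cdot)$ is bounded and Lipschitz on $U$ in every Schwartz seminorm.

Localisation is handled with the discs $\Omega_s=D(0,2-2^{-s/2})$, $s\ge j_0$. The radii of $\Omega_j$, $\Omega_{j-1/4}$, $\Omega_{j-1/2}$, $\Omega_{j-1}$ differ by at least $\frac1{12}2^{-j/2}$, which exceeds $3\cdot2^{-j}$ for $j>j_0$.

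\begin{lem}\label{repr}
There are functions $r_j=2^jW_j*R_j$, with $R_j\ge0$ and $\sum_{j>j_0}4^j\|r_j\|_2^2\lesssim\eta^2$, that have the following property. If $j>j_0$ and $G\in L_1$ equals $G_j$ in $\Omega_j$, then for $x\in\Omega_{j-1/4}$,
\[
 \Bigl|\bu_j(x)-\int\bk\bigl(u^j(x),2^j(x-x')\bigr)G(x')\,dx'\Bigr|\lesssim r_j(x)+4^{-j}(\eta+\|G\|_{H^{-3}}).
\]
\end{lem}

\begin{proof}
Let $F=\sum_{j_0<l\le j}F_l$. By Lemma~\ref{para}, the distribution
\[
 Z=P\bigl(\dv(A(u)\nabla u-h-h')-G-F\bigr)
\]
vanishes in $\Omega_j$. One has $\|F_l\|_2\lesssim2^lM\|\nabla u_l\|_2$, and
\[
 A(u)\nabla u=A(\bar u)\nabla(u-\bar u)+(A(u)-A(\bar u))\nabla u
\]
has norm $\lesssim M$ in $H^{-1}+L_1$. Hence $\|Z\|_{H^{-d-3}}\lesssim2^j\eta+\|G\|_{H^{-3}}$.

Fix $x$ and $y=u^j(x)$. Apply to $Z$ the inverse of the constant coefficient operator $P\dv(A(y)\nabla\cdot)$, composed with the multipliers that define $\bu_j$, and evaluate at $x$. The kernel is a Schwartz function at scale $2^{-j}$, and $x$ has distance $\gtrsim2^{-j/2}$ to the support of $Z$. So the result is $O(4^{-j}(\eta+\|G\|_{H^{-3}}))$. Up to this error, $\bu_j(x)$ is thus the value at $x$ of
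\[
 \bk(y,2^j\cdot)*\Bigl(G+F+\dv h^*-\dv\sum_l(A(u)^{l-3}-A(y))\nabla u_l\Bigr),\qquad h^*=h+h'-h''.
\]

For spectral reasons only $|l-j|\le4$ contributes, both in the last sum and in $h^*=\sum h^*_l$. For such $l$, \eqref{bmo} gives $|A(u)^{l-3}(x')-A(y)|\lesssim M(1+2^j|x-x'|)$. One can therefore take
\[
 R_j=\sum_{|l-j|\le4}(|h_l^*|+M|\nabla u_l|)+2^{-j}\sum_{j_0<l\le j}|F_l|.
\]
Then $\sum4^j\|r_j\|_2^2\lesssim\sum\|R_j\|_2^2\lesssim\eta^2$.
\end{proof}

\subsection{Proof of the Compensation Estimate}
Going from fine to coarse scales, $G_j$ will be written as a charge density $\rho_j$ plus localised terms of mean zero. The density is dominated by a function $\nu_j$, and the gauge ensures that the mass of $\nu_j$ hardly grows.

\smallskip
$1^\circ$. \emph{The construction.} Fix $J>j_0$ so large that $\|G_J\|_1\lesssim\|f\|_1+\eps\eta$; no constant will depend on $J$. Set $\rho_J=G_J$ and $\nu_J=c_H|G_J|$. Suppose that $j>j_0$ and that integrable functions $\rho_j$, $\nu_j$ are given with
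\begin{equation}\label{inv1}
 |\rho_j|\le\nu_j\ \text{ in }\R^2,\qquad H(u^j,\rho_j)\le\nu_j\ \text{ in }\Omega_j .
\end{equation}
Take a grid $\cG_j$ adapted to $\nu_j$, and let $\cS_j$ consist of the squares that meet $\Omega_{j-1/2}$. Their $2^{-j}$-neighbourhoods lie in $\Omega_{j-1/4}$. For $S\in\cS_j$ put
\begin{gather*}
 m_S=\int_S\rho_j,\qquad y_S=u^j(z_S),\qquad m_S'=m_S+\tau q(y_S,m_S),\\
 \bv_S(x)=\bk(y_S,2^j(x-z_S))m_S,\qquad F_S=4^j\bB(y_S)(\bv_S).
\end{gather*}
Thus $|m_S|\le\nu_S$, and $\bv_S$ is the field of a point charge $m_S$ at $z_S$. With $0/0=0$, define
\begin{gather*}
 e_j=\Bigl(F_j-\sum_{S\in\cS_j}F_S\Bigr)1_{\Omega_{j-1}},\qquad
 g_S=F_S+\Bigl(\rho_j-\frac{m_S'}{\nu_S}\nu_j\Bigr)1_S,\\
 \rho_{j-1}=\frac{m_S'}{\nu_S}\nu_j+e_j,\qquad
 \nu_{j-1}=\max\bigl(\nu_j,H(u^{j-1},\rho_{j-1})\bigr)\quad\text{on }S\in\cS_j .
\end{gather*}
Outside these squares let $\rho_{j-1}=\rho_j$ and $\nu_{j-1}=\nu_j$.

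Then \eqref{inv1} holds for $j-1$, and $\int g_S=0$ by \eqref{kern}. Since $\rho_{j-1}+\sum_Sg_S=\rho_j+F_j$ in $\Omega_{j-1}$, induction gives
\begin{equation}\label{inv2}
 G_j=\rho_j+\sum_{j<l\le J}\sum_{S\in\cS_l}g_S\quad\text{in }\Omega_j .
\end{equation}

Now fix $i$ with $j_0<i\le J$, and let $\mu=\|\nu_i\|_1$. It will be shown that, if $\eps+\mu$ is below a fixed small constant,
\begin{equation}\label{claim}
 \|\nu_{i-1}\|_1\le\|\nu_J\|_1+c(\eps+\mu)(\eta+\mu).
\end{equation}
In $2^\circ$--$4^\circ$, unspecified sums run over $i\le j\le J$ and $S\in\cS_j$, and Lemma~\ref{inter} is used with $\nu=\nu_i$.

\smallskip
$2^\circ$. \emph{Comparison with point charges.} For $S\in\cS_l$ the definition of $g_S$ gives
\begin{equation}\label{mom}
 \|g_S\|_1\lesssim\nu_S,\qquad
 \int|x-z_S|(1+2^l|x-z_S|)^4|g_S|\,dx\lesssim2^{-l}(\sigma_S+|m_S|^2).
\end{equation}
In particular $\int|x-z_S|^{1/2}|g_S|\lesssim2^{-l/2}\nu_S$. As $g_S$ has mean zero, the right hand side $G$ of \eqref{inv2} satisfies
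\begin{equation}\label{dual}
 |\langle G,\theta\rangle|\lesssim\|\nu_j\|_1\|\theta\|_{C^{1/2}},
\end{equation}
so $\|G\|_{H^{-3}}\lesssim\mu$. For $l>j$, \eqref{mom} also yields
\[
 |\bk(y,2^j\cdot)*g_S(x)|\lesssim2^{j-l}(\sigma_S+|m_S|^2)W_j(x-z_S).
\]

Introduce the majorants
\begin{gather*}
 p_j=\sum_{S\in\cS_j}|m_S|W_j(\cdot-z_S),\qquad
 t_j=\sum_{l>j}\sum_{S\in\cS_l}2^{j-l}|m_S|^2W_j(\cdot-z_S),\\
 \delta_j=r_j+s_j+t_j+Mp_j+4^{-j}(\eta+\mu).
\end{gather*}
Note that $\delta_j(x)\lesssim\delta_j(x')$ for $|x-x'|\le2^{-j}$. By Lemma~\ref{repr},
\[
 \bu_j(x)=\int\bk\bigl(u^j(x),2^j(x-x')\bigr)\rho_j(x')\,dx'+O(\delta_j(x)),\qquad x\in\Omega_{j-1/4}.
\]
In the part of this integral over $S\in\cS_j$, replace $x'$ by $z_S$ in the kernel, and then $u^j(x)$ by $y_S$. This gives $\bv_S(x)$ with an error $O((\sigma_S+M|m_S|)W_j(x-z_S))$. For $x\in\Omega_{j-1}$, the squares not in $\cS_j$ contribute $O(4^{-j}\mu)$. Consequently
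\begin{align}
 \bu_j&=\sum_{S\in\cS_j}\bv_S+O(\delta_j)&&\text{in }\Omega_{j-1},\label{glob}\\
 \bu_j&=\bv_S+O(\iota_S+\delta_j(z_S))&&\text{in }D(z_S,2^{-j}),\ S\in\cS_j.\label{loc}
\end{align}

\smallskip
$3^\circ$. \emph{Square sums.} Consider the finite numbers
\[
 X^2=\sum|m_S|^2,\qquad Y^2=\sum4^j\int_{D_2}\delta_j^2 .
\]
Then $\sum4^j\|p_j\|_2^2\lesssim X^2$ and $\sum\delta_j(z_S)^2\lesssim Y^2$. Moreover $\|t_j\|_\infty\le\mu^2$ and $\sum4^j\|t_j\|_1\lesssim X^2$. Together with Lemmas~\ref{inter} and \ref{repr}, this gives
\[
 Y\lesssim(\eta+\mu)(1+X).
\]

For $m\ne0$ the function $k_\Phi(y,\cdot)m$ is real analytic and non-trivial. The $A(y)$, $y\in U$, lie in a compact set of elliptic coefficients, so $|m|^2\lesssim\int_{D_1}|k_\Phi(y,x)m|^2dx$ uniformly in $y$. Hence \eqref{loc} implies
\[
 |m_S|\lesssim2^j\|u_j\|_{L_2(D(z_S,2^{-j}))}+\iota_S+\delta_j(z_S).
\]
Multiplication by $|m_S|$ and summation yield $X^2\lesssim\eps X+\mu^2+XY$. For small $\eps+\mu$ the two inequalities entail
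\begin{equation}\label{XY}
 X\lesssim\eps+\mu,\qquad Y\lesssim\eta+\mu .
\end{equation}

\smallskip
$4^\circ$. \emph{The growth of the mass.} Insertion of \eqref{glob} into $F_j=4^j\bB(u^j)(\bu_j)$ gives, in $\Omega_{j-1}$,
\[
 4^{-j}|e_j|\lesssim\delta_j(p_j+\delta_j)+\sum_{S\ne S'}\nu_S\nu_{S'}W_j(\cdot-z_S)W_j(\cdot-z_{S'})+M\sum_S|m_S|^2W_j(\cdot-z_S),
\]
with $S,S'\in\cS_j$. Since $\sum_{S'\ne S}\nu_{S'}W_j(z_S-z_{S'})\lesssim\iota_S$, it follows that
\begin{equation}\label{ej}
 \sum\|e_j\|_1\lesssim XY+Y^2+\mu^2+MX^2 .
\end{equation}

Let $\beta_S=2^{-j}\sum_{l\le j}\sup_S|\nabla u_l|$, which bounds both $2^{-j}|\nabla u^j|$ and $2^{-j}|\nabla u^{j-1}|$ on $S$. As $\sup_S|\nabla u_l|\lesssim4^l(W_l*|\nabla u_l|)(z_S)$, Lemma~\ref{inter} shows that
\begin{equation}\label{beta}
 \sum\beta_S\sigma_S\lesssim\sum_{l\in\Z}2^l\int s_l|\nabla u_l|\lesssim\eps\mu .
\end{equation}

The gauge is now used twice. First, convexity, (G2) and \eqref{inv1} give
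\[
 H(y_S,m_S)\le\int_SH(y_S,\rho_j)\le\nu_S+c\beta_S\sigma_S .
\]
Secondly, the solution of \eqref{ode} issuing from $(y_S,m_S)$ stays in $U\times V$ until time $\tau$, when it equals
\[
 \bigl(y_S+\tau L(y_S)m_S+O(|m_S|^2),\ m_S'+O(|m_S|^3)\bigr).
\]
On the other hand, by \eqref{loc} and \eqref{kern},
\[
 u^{j-1}(z_S)=y_S-u_j(z_S)=y_S+\tau L(y_S)m_S+O(\iota_S+\delta_j(z_S)).
\]
Since $H$ is Lipschitz in $m$ by (G1), conditions (G2) and (G3) imply for $x\in S$ that
\[
 H(u^{j-1}(x),m_S')-\nu_S\lesssim\beta_S\sigma_S+\beta_S\nu_S2^j|x-z_S|+|m_S|^3+|m_S|(\iota_S+\delta_j(z_S)).
\]
Multiply by $\nu_j/\nu_S$ and integrate over $S$. The definition of $\nu_{j-1}$ then gives
\[
 \int_S(\nu_{j-1}-\nu_j)\lesssim\beta_S\sigma_S+|m_S|^3+|m_S|(\iota_S+\delta_j(z_S))+\int_S|e_j| .
\]
By \eqref{ej} and \eqref{beta}, the sum of these increments is
\[
 \lesssim\eps\mu+(M+\mu)X^2+\mu^2+XY+Y^2 .
\]
In view of \eqref{XY} and $M\le\eta\lesssim\eps$, this proves \eqref{claim}.

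\smallskip
$5^\circ$. \emph{Conclusion.} Let $\mu_0=\|\nu_J\|_1+c\eps\eta$, so that $\mu_0\lesssim\|f\|_1+\eps\eta\lesssim\eps$. If $\mu\le2\mu_0$, the right hand side of \eqref{claim} equals $\mu_0+c(\eps+\eta+\mu)\mu$, which is at most $2\mu_0$ for small $\eps$. Downward induction on $i$ gives $\|\nu_{j_0}\|_1\le2\mu_0$.

Formulas \eqref{inv2} and \eqref{dual} now apply for $j=j_0$. Since $G_{j_0}=Q(u)+f-\dv h'$, $D_1\subset\Omega_{j_0}$ and $\|\theta\|_{C^{1/2}}\lesssim\|\nabla\theta\|_4$, the proposition follows. \qed

\subsection{Regularity}

\begin{proof}[Proof of Theorem~\ref{dec}]
By Proposition~\ref{comp} and the Hahn--Banach theorem, $Q(u)+f$ is in $D_1$ the divergence of a field with $L_{4/3}$-norm $\lesssim\|f\|_1+\eps\eta$. Also $\|(A(u)-A(\bar u))\nabla u\|_{4/3}\lesssim\eps M$. Hence
\[
 P\dv(A(\bar u)\nabla u)=P\dv h^0\ \text{ in }D_1,\qquad
 \|h^0\|_{4/3}\lesssim\zeta:=\eps M+\|f,h\|_{D_8}.
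\]
By Mikhlin's theorem this equation has a solution $w$ on $\R^2$ with $\|\nabla w\|_{4/3}\lesssim\zeta$. The difference $u-w$ solves a homogeneous elliptic system with constant coefficients in $D_1$, so $|\nabla(u-w)|\lesssim M+\zeta$ in $D_{1/2}$. For $\lambda\le\frac1{16}$, Poincar\'e's inequality bounds the mean oscillation of $u$ over $D_{8\lambda}$ by
\[
 c(\lambda+\eps\lambda^{-1/2})M+c\lambda^{-1/2}\|f,h\|_{D_8}.
\]
Choose $\lambda$, and then $\eps$, so that the first coefficient is at most $\lambda^\beta$. If $D(x',s)\subset D(x,\lambda r)$, then $D(x',s/\lambda)\subset D(x,r)$. So \eqref{decay} follows by rescaling each such disc to $D_8$.
\end{proof}

This proves (i)$\Rightarrow$(ii) in Theorem~\ref{main}. For a modulus with exponent $\alpha$, take $\beta>\alpha$ and $r$ so small that \eqref{decay} applies. Iteration gives
\begin{equation}\label{iter}
 [u]_{D(x,\lambda^kr)}\le\lambda^{k\beta}[u]_{D(x,r)}+c\,\omega(\lambda^kr).
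\end{equation}
Since $\lambda^{k\beta}\le\omega(\lambda^kr)/\omega(r)$, this proves (ii)$\Rightarrow$(iii).

\begin{cor}\label{smooth}
Let $u$ be a $K$-valued solution, under the assumptions of this section.
\begin{itemize}
\item[(a)] If $A$, $B$, $f$ and $h$ are $C^\infty$, then so is $u$.
\item[(b)] Let $\Omega$ be bounded and smooth, and $\|f,h\|_{D(x,r)}\le cr^\alpha$ for all discs in $\Omega$, where $0<\alpha<1$. If $u\in H^1(\Omega)$ has a continuous trace, then $u\in C(\overline\Omega)$.
\end{itemize}
\end{cor}

\begin{proof}
(a) All spaces are local here. The paradifferential parametrix \cite{Bo,Ta} gives the following linear fact. Let $P\dv(A(x)\nabla\cdot)$ be elliptic with $A(x)\in C^r$, $r>0$. If it maps $u\in H^1$ into $H_p^{s-d-2}$, where $1<p<\infty$ and $1\le s<1+r$, then $u\in H_p^s$.

By \eqref{iter}, $u\in C^\alpha$ for all $\alpha<1$. Since $Q(u)\in L_1\subset H_p^{s-2}$ for $s=p=\frac75$, also $u\in H^{7/5}_{7/5}$. Interpolation between these spaces, with $\alpha$ close to $1$, gives $\nabla u\in L_p$ for all $p<\infty$. So $u\in C^r$ for all $r<2$. Finally, $u\in C^r$ with $r>1$ implies $Q(u)\in C^{r-1}$, hence $u\in C^{r'}$ for all $r'<r+1$.

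(b) This is the argument of \cite{MS}. Let $r$ be the distance from $x$ to $\partial\Omega$. Summation of \eqref{iter} gives $|u(x)-u_{D(x,r)}|\lesssim\|\nabla u\|_{L_2(D(x,r))}+r^\alpha$. By the trace and Poincar\'e inequalities, $u_{D(x,r)}$ differs from the mean of the trace over $\partial\Omega\cap D(x,2r)$ by at most $c\|\nabla u\|_{L_2(\Omega\cap D(x,cr))}$. Both bounds tend to $0$ with $r$.
\end{proof}

\section{Necessity of the gauge condition}\label{nec}

\subsection{Trees}
In case (C), fix open sets $U\Subset U'\Subset\cO$. In case (P), let $U=U'=\R^N$.

A \emph{tree} $T$ is a finite rooted tree in which each edge $e$ carries a smooth curve
\[
 (y_e,m_e)\colon I_e=[t_e^-,t_e^+]\to U'\times V,\qquad t_e^-<t_e^+,\qquad\dot y_e=L(y_e)m_e .
\]
Each child $e'$ of $e$ ends where $e$ begins: $t_{e'}^+=t_e^-$ and $y_{e'}(t_e^-)=y_e(t_e^-)$. The root edge ends at time $0$, in the \emph{tip} $(y(T),m(T))$. The \emph{cost} of $T$ is
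\[
 c(T)=\sum_e\int_{I_e}|\dot m_e-q(y_e,m_e)|\,dt+\sum_e\Bigl|m_e(t_e^-)-\sum_{e'\text{ child of }e}m_{e'}(t_e^-)\Bigr|,
\]
ie the total charge supplied from outside. For $\kappa>0$, the curves $(y_e(\kappa t),\kappa m_e(\kappa t))$ form a tree with cost $\kappa c(T)$ and tip $(y(T),\kappa m(T))$.

\begin{lem}\label{value}
If $|m(T)|\le Cc(T)$ for all trees, there is a gauge over $U$. In case \textup{(P)} it is independent of $y$.
\end{lem}

\begin{proof}
One may assume $C\ge1$. Set
\[
 H_0(y,m)=\inf\Bigl(\sum c(T_i)+\Bigl|m-\sum m(T_i)\Bigr|\Bigr),
\]
over all finite, possibly empty, families of trees with $y(T_i)=y$. This function is subadditive and positively homogeneous in $m$, and $|m|/C\le H_0\le|m|$. By attaching a family as the children of a new edge, one finds for every smooth curve in $U'\times V$ with $\dot y=L(y)m$ that
\begin{equation}\label{dpp}
 H_0(y,m)\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}|\dot m-q(y,m)|\,dt .
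\end{equation}
In case (P), $H_0$ is independent of $y$, hence it is a gauge.

In case (C) it remains to obtain (G2). Let $L^+=L^T(LL^T)^{-1}$, with $|L^+|\le c_1$ on $U'$. For $y\in U$ and $|z|\le\delta$ put
\begin{gather*}
 n=m+c_2|m|L^+(y)z,\qquad H_1(y,z,m)=H_0(y+z,n)+c_1c_2|z||m|,\\
 H(y,m)=\sup_{|z|\le\delta}\,(1-|z|/\delta)\,H_1(y,z,m).
\end{gather*}
The constant $c_2$ is fixed below, and afterwards $\delta\le1/c_2$ is taken small.

Now $H_0(y+z,\cdot)$ is a supremum of linear forms $p$ with $|p|\le1$. Thus $H_1$ is a supremum of functions $p\cdot m+c_2(p\cdot L^+z+c_1|z|)|m|$, in which $|m|$ has a non-negative coefficient. So $H_1$ is convex in $m$ and $H_1\ge|m|/C$, whence (G1).

For (G2), compare $z$ at $y$ with $z'=z+y-y'$ at $y'$. If $|z'|>\delta$, then $1-|z|/\delta\le|y-y'|/\delta$. Otherwise the first argument of $H_0$ is unchanged, and $H_0$ is Lipschitz in the second. In both cases the loss is $O(|y-y'||m|)$.

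For (G3), let $(y,m)$ solve \eqref{ode} on $[t_1,t_2]$, with $m\ne0$. Given $z(t_2)$ with $|z(t_2)|\le\delta$, solve backwards
\[
 \dot z=L(y+z)n-L(y)m=c_2|m|z+(L(y+z)-L(y))n .
\]
While $|z|\le\delta$ one has $|n|\le(1+c_1)|m|$, so the last term is at most $c_3|z||m|$ with $c_3$ independent of $c_2$. With $c_2=c_3+1$ this gives $\frac d{dt}|z|\ge|z||m|$. In particular $|z|\le\delta$ on $[t_1,t_2]$.

The curve $(y+z,n)$ is admissible in \eqref{dpp}, and $|\dot n-q(y+z,n)|\lesssim|z||m|^2$. Hence $H_1$ grows at most at the rate $c_4|z||m|^2$, with $c_4$ independent of $\delta$. It follows that, in the sense of measures,
\[
 \frac d{dt}\bigl((1-|z|/\delta)H_1\bigr)\le\Bigl(c_4-\frac1{C\delta}\Bigr)|z||m|^2\le0
\]
for small $\delta$. Taking the supremum over $z(t_2)$ yields (G3).
\end{proof}

\subsection{Realisation of trees by solutions}

\begin{lem}\label{real}
There is $c_0$, depending only on the system and on $U'$, with the following property. To each tree $T$ with tip $(y_*,m_*)$ there are $C_T\ge1$ and solutions $u_\kappa\in y_*+C_0^\infty(D_2)$ of \eqref{sys} on $\R^2$, with data $f_\kappa$, $h_\kappa$, such that for $\kappa\to0^+$:
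\begin{itemize}
\item[(a)] $\|\nabla u_\kappa\|_2\to0$, and $\operatorname{dist}(u_\kappa,U')\to0$ uniformly;
\item[(b)] $\|f_\kappa,h_\kappa\|_{D(x,r)}\le\kappa\bigl(c_0c(T)+C_T\min(r,1)+o(1)\bigr)$, uniformly in $x$ and $r$;
\item[(c)] $\liminf\kappa^{-1}[u_\kappa]_{D_r}\ge|m_*|/c_0$ for every $r>0$.
\end{itemize}
\end{lem}

\begin{proof}
Implicit constants may depend on $T$, and $\Lambda=\log(1/\kappa)$. Rescale $T$ by $\kappa$, keeping the notation for the curves. Then $|I_e|\approx1/\kappa$, while $m_e$ and $\dot y_e$ are $O(\kappa)$ and $\dot m_e=O(\kappa^2)$.

Give the root edge the centre $0$, and the $i$th child of $e$ the centre $z_e+(i\kappa\exp t_e^-,0)$. Call two distinct edges \emph{unrelated} if neither descends from the other. If their paths to the tip meet at time $t_v$, then $|z_e-z_{e'}|\ge\frac12\kappa\exp t_v$. Set
\begin{gather*}
 w_{e,t}(x)=k_\phi\bigl(y_e(t),e^{-t}(x-z_e)\bigr)m_e(t),\qquad
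 \psi_{e,t}(x)=e^{-2t}\check\Psi(e^{-t}(x-z_e)),\\
 u=y_*+\sum_e\int_{I_e}w_{e,t}\,dt .
\end{gather*}
Then $|\nabla u|\lesssim\kappa\sum_e|x-z_e|^{-1}$, so $\|u\|_*\lesssim\kappa$.

\smallskip
$1^\circ$. \emph{The values of $u$.} With $D_{e,t}=D(z_e,e^t)$, \eqref{kern} gives
\[
 w_{e,t}(x)=-\dot y_e(t)1_{D_{e,t}}(x)+O\bigl(\kappa\exp(-|t-\log|x-z_e||)\bigr).
\]
Remove intervals of length $2\Lambda$ from both ends of each $I_e$; this changes $u$ by $O(\kappa\Lambda)$. Two of the remaining discs are disjoint if their edges are unrelated, and nested otherwise. So the $(e,t)$ with $x\in D_{e,t}$ form a path to the tip, or the empty set. Integration of $\dot y_e$ along this path shows that $u(x)$ is within $O(\kappa\Lambda)$ of some $y_e(t)$.

Moreover, $\int\psi_{e,t}w_{e',t'}\,dx$ equals $w_{e',t'}(z_e)$ for $t'\ge t+1$, vanishes for $t'\le t-1$, and is $O(\kappa)$ otherwise. The same argument therefore gives
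\begin{equation}\label{mean}
 \int\psi_{e,t}\,u\,dx=y_e(t)+O(\kappa\Lambda),\qquad t\in I_e .
\end{equation}

\smallskip
$2^\circ$. \emph{The principal part.} A family $g_t$ is said to have \emph{size} $\sigma$ if $\|g_t\|_p\lesssim\sigma e^{t(2/p-1)}$ for $p=\frac43$ and $p=4$. For families of sizes $\sigma$, $\sigma'$, H\"older's inequality gives
\begin{equation}\label{size}
 \int|g_t||g'_{t'}|\,dx\lesssim\sigma\sigma'e^{-|t-t'|/2},\qquad
 \Bigl\|\int_{I_e}g_t\,dt\Bigr\|_2\lesssim\sigma\kappa^{-1/2}.
\end{equation}
The family $\nabla w_{e,t}$ has size $\kappa$, so $\|\nabla u\|_2\lesssim\kappa^{1/2}$. By \eqref{mean} and \eqref{bmo}, $|u-y_e(t)||\nabla w_{e,t}|$ has size $\kappa^2\Lambda$.

Let $\equiv$ denote equality modulo the null space of $P$ and modulo terms $f+\dv h$ with $\|f\|_1+\|h\|_2=o(\kappa)$. Since $\phi(e^t\xi)=-\partial_t\Psi(e^t\xi)$, it follows from \eqref{size} and \eqref{kern} that
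\begin{equation}\label{lin}
 \dv(A(u)\nabla u)\equiv\sum_e\int_{I_e}\dv\bigl(A(y_e)\nabla w_{e,t}\bigr)dt
 \equiv-\sum_e\int_{I_e}(\partial_t\psi_{e,t})\,m_e\,dt .
\end{equation}

\smallskip
$3^\circ$. \emph{The quadratic part.} Expand $Q(u)$ as a sum of double integrals of $B(u)(\nabla w_{e,t},\nabla w_{e',t'})$. By \eqref{size}, each of the following changes costs $O(\kappa^2\Lambda)$ in $L_1$.

First, $B(u)$ is replaced by $B(y_e(t))$.

Secondly, the terms with $e\ne e'$ are dropped. For related edges, $I_e$ and $I_{e'}$ do not overlap. For unrelated ones, \eqref{size} handles the part where $\max(t,t')\ge t_v-2\Lambda$. In the remaining part the centres are $\gtrsim1/\kappa$ radii apart, so the integrand has $L_1$-norm $O(\kappa^4)$ by the rapid decay of $k_\phi$.

Thirdly, for $e=e'$ the parameters $(y_e(t'),m_e(t'))$ are replaced by $(y_e(t),m_e(t))$, which is a change of size $\kappa^2|t-t'|$. Then the $t'$-integration is extended to $\R$.

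What is left is $\sum_e\int e^{-2t}\Theta_{e,t}(e^{-t}(x-z_e))\,dt$, where $\Theta_{e,t}=B(\nabla k_\phi m,\nabla E\,m)$ is evaluated at $(y_e(t),m_e(t))$. Since $\nabla k_\phi(y,0)=0$, this is $O(\kappa^2)$ and rapidly decreasing. By \eqref{Eq}, $\Theta_{e,t}-q\check\Psi$ has integral zero. So it is the divergence of a field that is $O(\kappa^2(1+|x|)^{-2})$, namely its image under $\nabla\Delta^{-1}$. After rescaling, these fields form a family of size $\kappa^2$. Hence
\[
 Q(u)\equiv\sum_e\int_{I_e}\psi_{e,t}\,q(y_e,m_e)\,dt .
\]

\smallskip
$4^\circ$. \emph{The data.} Integration by parts in \eqref{lin} now gives
\[
 \cN(u)\equiv\sum_e\int_{I_e}\psi_{e,t}\,(\dot m_e-q(y_e,m_e))\,dt-\sum_e\psi_{e,t}\,m_e\Big|_{t_e^-}^{t_e^+}.
\]
At a vertex, $\|\psi_{e,t}-\psi_{e',t}\|_1=O(\kappa)$ for each child $e'$ of $e$. Apart from the term $-\kappa m_*\check\Psi$ from the tip, the right hand side therefore has $L_1$-norm at most $\|\check\Psi\|_1\kappa c(T)+O(\kappa^2)$.

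Put $u_\kappa=y_*+\chi(u-y_*)$, where $\chi\in C_0^\infty(D_2)$ equals $1$ near $\overline D_1$. For $|x|\ge1$ one has $|u-y_*|+|\nabla u|\lesssim\kappa|x|^{-3}$. So the cut-off and the tip only add data that are pointwise $O(\kappa(1+|x|)^{-3})$. This proves (a) and (b).

Finally, locally uniformly in $0<|x|<1$,
\[
 \kappa^{-1}\nabla u_\kappa\to\int_1^\infty(\nabla k_\phi)(y_*,rx)m_*\,dr=\nabla E(y_*,x)m_*+O(1).
\]
Consider the mean oscillation of $\kappa^{-1}u_\kappa$ over $D(sz,s)$, where $|z|=2$. For $\kappa\to0$ and then $s\to0$, it tends to that of $E(y_*,\cdot)m_*$ over $D(z,1)$. The supremum of the latter over $z$ is positive for $m_*\neq0$, hence $\ge|m_*|/c_0$ by compactness. This proves (c).
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}
Suppose that (i) fails. By Lemma~\ref{value} there are $U'$ and trees $T_k$ with $|m(T_k)|=1$ and $c(T_k)\le1/k$. In case (P) one can take $y(T_k)=0$, and in case (C) a subsequence of the $y(T_k)$ converges as fast as desired. With $x_k=(2^{-k},0)$, there is then a Lipschitz function $u_0$, with values in a compact subset of $\cO$, that equals $y(T_k)$ on $D(x_k,2^{-k-3})$ for every $k$. It solves \eqref{sys} with bounded data.

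Let $v_k$, $f_k$, $h_k$ be given by Lemma~\ref{real} for $T_k$ and $\kappa=\kappa_k$, and set
\[
 \omega_k(r)=\sup_{x\in\R^2,\ s\ge1}s^{-1/2}\|f_k,h_k\|_{D(x,sr)},\qquad r_k=(kC_{T_k})^{-2}.
\]
Then $\omega_k$ is non-decreasing, $r^{-1/2}\omega_k(r)$ is non-increasing, and $\omega_k(r)\to0$ for $r\to0$. The $\kappa_k$ are chosen successively so small that, in case (C), all $v_k$ have values in one compact subset of $\cO$, and that
\begin{gather*}
 \omega_k(r_k)\le(c_0+2)\frac{\kappa_k}k,\qquad [v_k]_{D_{r_k}}\ge\frac{\kappa_k}{2c_0},\\
 \sup\omega_k+\|\nabla v_k\|_2\le2^{-k}\frac{\kappa_l}l\quad\text{for }l<k .
\end{gather*}
Then choose radii $R_k\le2^{-k-4}$ successively, such that
\[
 (R_kr_k)^{1/2}+\sum_{l<k}\omega_l(R_kr_k/R_l)\le\kappa_k/k .
\]

The terms of the series
\[
 u=u_0+\sum_k\bigl(v_k((\cdot-x_k)/R_k)-y(T_k)\bigr)
\]
have gradients that live on disjoint sets. So $u\in H^1(D_1)$, and $u$ solves \eqref{sys} with the sum of the rescaled data. These data are bounded as in (IR) by the modulus
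\[
 \omega(r)=cr^{1/2}+\sum_k\omega_k(r/R_k).
\]
But $\omega(R_kr_k)\lesssim\kappa_k/k$, whereas $[u]_{D(x_k,R_kr_k)}\gtrsim\kappa_k$. Hence (IR) fails. \qed

\section{Singular solutions with zero data}\label{sing}

The simplest obstruction to a gauge is a ray along which the charge blows up. This already destroys hypoellipticity.

\begin{thm}\label{idem}
In case \textup{(P)}, suppose that $q(m_0)=m_0\ne0$. Then $P\cN(u)=0$ has an $H^1$-solution in a disc around $0$ such that, for some $\gamma>1$ and $t=\log|x|\to-\infty$,
\[
 \nabla u=|t|^{-1}\nabla E(x)m_0+O(|x|^{-1}|t|^{-\gamma}),\qquad u=-Lm_0\log|t|+O(1).
\]
In particular $\nabla u\notin L_p$ for $p>2$.
\end{thm}

\begin{proof}
Let $C=q'(m_0)$, and take $\gamma\in\,]1,2[\,$ different from the real parts of its eigenvalues. For large $t_0$, consider continuous $V$-valued functions $n$ on $t\le-t_0$ and $F$ on $0<|x|\le e^{-t_0}$, the latter extended by zero. They are normed by
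\[
 \|n\|=\sup|t|^\gamma|n(t)|,\qquad\|F\|=\sup|x|^2t^2|F(x)|.
\]
Two linear operators are needed, with bounds independent of $t_0$.

The first is $RF(x)=\nabla E*F(x)-\nabla E(x)\int_{|x'|<|x|}F$. Its kernel is $O(|x'||x|^{-2})$ for $|x'|<|x|/2$ and $O(|x-x'|^{-1})$ elsewhere. Hence
\[
 |RF(x)|\lesssim|x|^{-1}t^{-2}\|F\| .
\]

The second solves $\dot n-Cn/|t|=\psi$. In the variables $s=\log|t|$ and $\tilde n=|t|^\gamma n$, this equation reads $\partial_s\tilde n=(\gamma-C)\tilde n-|t|^{\gamma+1}\psi$. As $\gamma-C$ has no imaginary eigenvalue, convolution with the exponentially decaying Green's function gives a solution $n=S\psi$ with $\|n\|\lesssim\sup|t|^{\gamma+1}|\psi|$.

Given $(n,F)$, put $m=m_0/|t|+n$ and $w=\nabla E(x)m(t)+RF$, and define
\[
 F^*=B(w,w),\qquad n^*=S\Bigl(q(n)+e^t\int_{|x|=e^t}F^*-q(m)\Bigr).
\]
By \eqref{Eq}, $q(m)$ cancels the part of the circle integral that does not contain $RF$. On the set where $\|n\|\le1$ and $\|F\|\le c_1$, the argument of $S$ is therefore $O(|t|^{-2\gamma}+|t|^{-3})$. For a suitable $c_1$ and large $t_0$, the map $(n,F)\mapsto(n^*,F^*)$ preserves this set, and by bilinearity it has Lipschitz constant $O(t_0^{1-\gamma}+t_0^{\gamma-2})$. So it has a fixed point.

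Since $q(m)=m_0/t^2+Cn/|t|+q(n)$, the fixed point satisfies $\dot m=e^t\int_{|x|=e^t}F$. As $m(-\infty)=0$, this means that $m(t)=\int_{|x|<e^t}F$, so $w=\nabla E*F$. Thus $u=E*F$ fulfils
\[
 P\dv(A\nabla u)=PF=PQ(u)
\]
in the whole disc $|x|<e^{-t_0}$. The formula for $\nabla u=w$ is immediate, and it shows that $\nabla u\in L_2$. The one for $u$ follows by radial integration, since $x\cdot\nabla E=L$.
\end{proof}

Every homogeneous quadratic map $q$ has a non-trivial fixed point or a non-trivial zero \cite{KY}. So a hypoelliptic system of type (P) must have $q(m)=0$ for some $m\ne0$.

\section{The von Karman equations and other examples}\label{appl}

\subsection{Gauges from convex functions}
The next lemma produces gauges that are neither smooth nor even in $m$. The coefficients are as in Section~\ref{suff}.

\begin{lem}\label{conv}
Let $\varphi$ be smooth, with $\varphi$ and $\nabla\varphi$ bounded and Lipschitz on $U$. Suppose that, for some $c>0$,
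\[
 \frac d{dt}|m|\le c\,\frac{d^2}{dt^2}\varphi(y)
\]
along all solutions of \eqref{ode} in $U\times(V\setminus0)$. Then there is a gauge over $U$.
\end{lem}

\begin{proof}
The function $p=\frac d{dt}\varphi(y)=\nabla\varphi\cdot Lm$ is linear in $m$. So (G1) and (G2) hold for
\[
 H=\max\bigl(e^{-c_1\varphi}|m|,\ c_2(|m|-cp)\bigr).
\]
The second entry is non-increasing by assumption. Where $cp\ge|m|/2$, the first is so for large $c_1$, as $|\dot m|\lesssim|m|^2$. Elsewhere the second entry is the strictly larger one, if $c_2>2\sup e^{-c_1\varphi}$.
\end{proof}

\subsection{Proof of Theorem~\ref{vK}}
For symmetric matrices $S$, let $P_0S=\partial_2^2S_{11}+\partial_1^2S_{22}-2\partial_1\partial_2S_{12}$. The bracket in divergence form, as in \cite[Sect.~6]{J}, is $[v,w]=-P_0(\nabla v\odot\nabla w)$, where $\odot$ is the symmetrised tensor product. Smooth right hand sides are locally of the form $P_0S$ with $S$ smooth. So \eqref{vKeq} has the form \eqref{sys}, when $V$ consists of pairs of symmetric matrices, $P=(P_0,P_0)$ and
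\[
 \cN(u)=(I\Delta u_1,\ I\Delta u_2)-(-\nabla u_1\odot\nabla u_2,\ \nabla u_1\otimes\nabla u_1).
\]
For $\xi=(\cos\theta,\sin\theta)$ one has $\Gamma m=(g_1,g_2)$ with $g_i=\xi^\perp\cdot m_i\xi^\perp$. The asymptotic system is therefore
\[
 \dot y_i=\frac{\operatorname{tr}m_i}{4\pi},\qquad
 \dot m_1=\frac{-1}{4\pi^2}\int_0^{2\pi}g_1g_2\,\xi\otimes\xi\,d\theta,\qquad
 \dot m_2=\frac1{4\pi^2}\int_0^{2\pi}g_1^2\,\xi\otimes\xi\,d\theta .
\]

Here $\ddot y_2\gtrsim|m_1|^2$ and $|m\cdot\dot m|\lesssim|m_1|^2|m_2|$, so $\frac d{dt}|m|\lesssim\ddot y_2$. Lemma~\ref{conv} with $\varphi=y_2$ gives a gauge over every strip $|y_2|<R$. The first assertion now follows from Corollary~\ref{smooth}.

For the second, take $m_0=8\pi(\operatorname{diag}(-1,1),I)$. Then $g_1=8\pi\cos2\theta$ and $g_2=8\pi$. Since
\[
 \int_0^{2\pi}\cos2\theta\ \xi\otimes\xi\,d\theta=\frac\pi2\operatorname{diag}(1,-1),\qquad
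 \int_0^{2\pi}\cos^22\theta\ \xi\otimes\xi\,d\theta=\frac\pi2I,
\]
one finds $q(m_0)=m_0$ and $Lm_0=(0,4)$. So Theorem~\ref{idem} applies. \qed

\subsection{Further examples}

\begin{exmp}[One-sided conditions]
Consider $\Delta u=Q(u)$, and suppose as in \cite{Wi} that $y\cdot B(y)(p,p)\ge-\vartheta|p|^2$ with $\vartheta<1$. For $\varphi=|y|^2/2$ one has $\frac{d^2}{dt^2}\varphi(y)\ge(1-\vartheta)|m|^2/4\pi^2$. So Lemma~\ref{conv} gives a gauge over every bounded set.
\end{exmp}

\begin{exmp}[Variational problems]
Let $\mathcal E(u)=\frac12\int A(u)\nabla u\cdot\nabla u$, where $A$ is smooth and symmetric and satisfies the Legendre--Hadamard condition. Conformal invariance is not assumed. The Euler--Lagrange system has $\Gamma=a^{-1}$ and $B_i=\frac12\partial_{y_i}A$, whence
\[
 q_i=-\tfrac12\,\partial_{y_i}(m\cdot L(y)m).
\]
Thus \eqref{ode} is the geodesic flow of the metric $L^{-1}$, and $(m\cdot L(y)m)^{1/2}$ is a gauge. All bounded critical points in $H^1$ are therefore smooth.

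The same holds for critical points among maps into a closed submanifold of $\R^N$. Indeed, let $\pi$ be the nearest point projection on a tubular neighbourhood $\cO$. Such a map is a free critical point of $\mathcal E(\pi(u))+\frac12\int|\nabla(u-\pi(u))|^2$, which is an energy of the above type on $\cO$.
\end{exmp}

\begin{exmp}[The stationary Navier--Stokes equation]
A divergence free $v\in L_2$ is locally $\nabla^\perp u$ with $u\in H^1$. The curl of the equation has the form \eqref{sys}, with $P=\operatorname{curl}\dv$ acting on trace free symmetric matrices. Here $\cN(u)=\nabla v+\nabla v^T-(v\otimes v)^\circ$, where $\circ$ denotes the trace free part. So $q(m)$ is a multiple of
\[
 \int_{|\xi|=1}(\xi^\perp\cdot m\xi)^2(\xi^\perp\otimes\xi^\perp)^\circ .
\]
The integrand changes sign under rotation by $\pi/2$. Hence $q=0$ and $|m|$ is a gauge, so $L_2$-solutions with smooth forces are smooth. This is the endpoint between the regularity in $L_{2,1}$ from \cite{Le} and the singular solutions below $L_2$ from \cite{ABGN}.
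\end{exmp}

\section{Final remarks}\label{final}

To decide inverse regularity for a system as in Theorem~\ref{main}, one computes $L$ and $q$ and studies \eqref{ode}. A gauge yields the decay estimate, while trees with unbounded ratio $|m(T)|/c(T)$ yield a counterexample.

\subsection{A last example}
The equivalence concerns (IR) for the whole scale of moduli. Hypoellipticity alone is a weaker property. Eg
\[
 \Delta u_1=0,\qquad\Delta u_2=|\nabla u_1|^2
\]
has only smooth solutions, but $\dot m_1=0$, $\dot m_2=m_1^2/2\pi$ has unbounded orbits, so (IR) fails in case (P). For hypoellipticity itself, Theorem~\ref{main} gives a sufficient condition and Theorem~\ref{idem} a necessary one; a characterisation is not obtained here.

\subsection{Other problems}
When the coefficients depend on $u$ and $L(y)$ is not surjective, the proof in Section~\ref{nec} still shows that (IR) implies the existence of a function $H_0$ with (G1) and (G3). Whether (G2) can be arranged in that case is left open. So are the analogous problems for $H^{n/2}$-solutions in dimensions $n>2$, and boundary conditions other than the one in Corollary~\ref{smooth}.

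\end{document}
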